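\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T^d}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[H\"older Euler flows with a minimal set of singular times]{H\"older solutions to the incompressible Euler equations with the smallest possible set of singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$ and $0\le\beta<\frac13$. A $C^\beta$ solution of the Euler equations on the $d$-dimensional torus which does not conserve the energy is singular on a set of times of dimension at least $\frac{2\beta}{1-\beta}$. We prove that this bound is attained, as conjectured by De Rosa and Haffter. Our solutions belong to $L^r_tC^\sigma_x$ for all $r\geq1$ and $\sigma<\beta+\frac{1-3\beta}{r}$, and this range is optimal for every $r$. For the Cauchy problem, we show that every smooth datum is a $C^\beta$ limit of data with infinitely many admissible solutions of this kind. The proof is self-contained and includes the flexible part of Onsager's conjecture in every dimension.
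\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns H\"older continuous solutions of the Euler equations on the torus $\T=(\R/2\pi\Z)^d$, $d\ge2$:
\begin{equation}\label{E:euler}
\left\{\begin{aligned}
&\partial_tv+\dv(v\otimes v)+\nabla p=0&&\text{in }\T\times(0,T),\\
&\dv v=0&&\text{in }\T\times(0,T),\\
&v(\cdot,0)=v_0&&\text{in }\T.
\end{aligned}\right.
\end{equation}
A \emph{$C^\beta$ solution} is a field $v\in C^\beta(\T\times[0,T];\R^d)$ which satisfies \eqref{E:euler} in the sense of distributions. For $\beta=0$ this means that $v$ is continuous. The \emph{energy} of $v$ is $E(t)=\int_{\T}|v(x,t)|^2dx$, and $v$ is \emph{admissible} if $E(t)\le E(0)$ for all $t$.

Onsager \cite{Ons} predicted that $E$ is constant if $\beta>\frac13$ and need not be constant if $\beta<\frac13$. The first assertion was proved in \cite{Eyi,CET}. The programme started by De Lellis and Sz\'ekelyhidi in \cite{DS1,DS2} led to the proof of the second, by Isett \cite{Ise2} for $d=3$ (see also \cite{BDSV}) and by Giri and Radu \cite{GR} for $d=2$. Daneri \cite{Dan} brought these methods to the Cauchy problem and found H\"older data with infinitely many admissible solutions of exponent $\beta<\frac1{16}$. Such data are now known to be dense in $L^2$ for every $\beta<\frac13$, see \cite{DSz,DRS}, and \cite{DLY} for $d=2$. Explicit rough data with many admissible solutions are given in \cite{CZZ}.

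These theorems determine how rough a non-conservative solution has to be. They do not determine how often it has to be rough. Turbulent dissipation is observed to be intermittent, and in the simplest description of this phenomenon \cite{FSN} it takes place on a fractal set whose dimension is tied to the H\"older exponent. Rigorous constraints of this type were found in \cite{DH,DI,DDII}. The basic one involves the number
\begin{equation}\label{E:gamma}
\gamma:=\frac{2\beta}{1-\beta}.
\end{equation}
The energy of a $C^\beta$ solution is $\gamma$-H\"older continuous \cite{Ise1,CDR}. Hence a solution which is smooth outside a closed set of times $\Sigma$ conserves the energy unless $\dim_H\Sigma\ge\gamma$. De Rosa and Haffter \cite{DH} made this observation and conjectured that it is sharp. For $d=3$ they constructed non-conservative $C^\beta$ solutions for which $\dim_H\Sigma$ is at most any given number larger than $\frac{1+\gamma}2$. To our knowledge this is the best result so far. Smaller singular sets occur in the work of Cheskidov and Luo \cite{CL}, for solutions in $L^{3/2-}_tC^{1/3}_x\cap L^1_tC^{1-}_x$ with no bound on the energy. The intermittent solutions of \cite{NV} come with no statement on their singular set.

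Our purpose is to prove the conjecture of \cite{DH}, with the exact dimension and for all $d\ge2$. Fix $0\le\beta<\frac13$ and put
\[
\sigma_r:=\beta+\frac{1-3\beta}{r},\qquad 1\le r\le\infty .
\]

\begin{definition}
We denote by $\cS_\beta$ the class of $C^\beta$ solutions $v$ such that
\begin{itemize}
\item[(i)] $v$ is smooth on $\T\times([0,T]\setminus\Sigma)$, where $\Sigma$ is a closed set of upper Minkowski dimension at most $\gamma$;
\item[(ii)] $v\in L^r(0,T;C^\sigma(\T))$ whenever $1\le r<\infty$ and $0\le\sigma<\sigma_r$.
\end{itemize}
\end{definition}

\begin{theorem}\label{T:main}
Let $d\ge2$ and $0\le\beta<\frac13$. Let $v_1,v_2$ be smooth solutions of the Euler equations on $\T\times[0,T]$ with the same spatial mean. Then there is $v\in\cS_\beta$ with
\[
v=v_1\ \text{ on }[0,\tfrac T3],\qquad v=v_2\ \text{ on }[\tfrac{2T}3,T].
\]
If $v_1$ and $v_2$ have different energies, then the Hausdorff and Minkowski dimensions of $\Sigma$ are both equal to $\frac{2\beta}{1-\beta}$, and $v\notin L^r(0,T;C^\sigma)$ whenever $1\le r\le\infty$ and $\sigma>\sigma_r$.
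\end{theorem}

The exponents $r\sigma_r=r\beta+1-3\beta$ are those of the model in \cite{FSN}. Since $\sigma_3=\frac13$, all these solutions lie in $L^3_tC^{1/3-}_x$, just below the class in which \cite{CET} gives conservation of energy. For $\beta=0$ we obtain continuous non-conservative solutions which are smooth outside a set of times of dimension zero and lie in $L^r_tC^{1/r-}_x$ for every $r\ge1$. Taking $v_1=0$ one recovers the existence of non-conservative $C^\beta$ solutions proved in \cite{Ise2,GR}, which we do not use.

For the Cauchy problem we prove the following.

\begin{theorem}\label{T:cauchy}
Let $d\ge2$ and $0\le\beta<\frac13$. Let $\bar v_0$ be a smooth divergence-free field whose classical solution exists on $[0,T]$. Then $\bar v_0$ is a limit in $C^\beta(\T)$ of data $v_0$ with the following property. For every $t_*\in(0,T]$ there are infinitely many solutions $v\in\cS_\beta$ of \eqref{E:euler} which are pairwise distinct on $[0,t_*]$ and satisfy $E(t)<E(0)$ for all $t\in(0,T]$.
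\end{theorem}

The new feature here is the partial regularity of the solutions. We do not claim that their energy is monotone or that they satisfy the local energy inequality. There is an obstruction to this. By weak-strong uniqueness \cite{BDS}, a solution with nonincreasing energy which is smooth at one time stays smooth for as long as the classical solution exists, hence forever if $d=2$.

The proof is an iteration on \emph{chains}, by which we mean piecewise smooth exact solutions with finitely many small jumps in time. To remove a jump we use a time window of length $\tau$. We switch on a fast plane wave, let its Reynolds stress push the flow from one solution to the other, and switch it off again.

In the usual schemes the amplitude of the wave is dictated by the stress to be cancelled. This produces an error during the whole life of the wave, and concentrating that error in time is costly. We instead let the wave and the mean flow evolve according to the Euler equations, to arbitrarily high order. Significant errors then arise only while the wave is being switched on or off. All other errors are so small that they can be removed in much shorter windows, which do not affect the dimension. A freely evolving wave delivers the required stress only approximately, so the procedure is repeated with decreasing amplitudes until the defect is negligible too.

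The dimension comes from counting energy. The wave has energy about $\tau^\gamma$. We build it by smaller jumps, with windows of length $\tau^b$, $b>1$, each of which supplies an energy of about $\tau^{b\gamma}$. One window of length $\tau$ is thus replaced by about $(\tau/\tau^b)^\gamma$ windows of length $\tau^b$.

Several ingredients are borrowed. The use of exact local solutions is Isett's gluing \cite{Ise2}, and the use of potentials to measure their differences comes from \cite{Ise2,BDSV}. Errors were localized in time in \cite{Dan,Buc}, and in \cite{BCV,DH,CL} this was used to bound the singular set. Waves with different directions are separated in time in \cite{CL,GR}, and repeating the correction a large fixed number of times resembles the Newton steps of \cite{GR}. Two-scale expansions for the Euler equations go back to \cite{MPP}, see also \cite{Che}. Freely evolving oscillations at successive scales also underlie recent blow-up constructions such as \cite{ABC}.

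\subsection{Structure of the paper}
Section \ref{S:step} defines chains and states the main perturbation step, Proposition \ref{P:step}. Section \ref{S:prelim} collects some elementary estimates. In Section \ref{S:constr} we construct the approximate solution, and in Section \ref{S:proofstep} we turn it into a chain and prove Proposition \ref{P:step}. Theorem \ref{T:main} is proved in Section \ref{S:main} and Theorem \ref{T:cauchy} in Section \ref{S:data}.

\subsection{Notation}
All norms refer to the space variable. We write $\|f\|_0$ for the supremum norm, $[f]_N$ for the supremum norm of the derivatives of order $N\in\N$, and $[f]_s$ for the H\"older seminorm when $s\notin\N$. For $0<\sigma<1$ we put $\|f\|_\sigma=\|f\|_0+[f]_\sigma$. Repeated indices are summed, and $(\dv S)_i=\partial_jS_{ij}$.

The class $\cS_\beta$ is invariant under Galilean transformations, so we assume that all solutions have mean zero. We denote by $\cP$ the $L^2$ projection onto divergence-free fields with mean zero. For such a field $z$ we set
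\[
\cR z:=\Delta^{-1}\big(\nabla z+(\nabla z)^T\big).
\]
Then $\cR z$ is symmetric, $\dv\cR z=z$ and $\|\cR z\|_0\le C\|z\|_0$.

\section{Main perturbation step}\label{S:step}

Let $\mu:=\frac1{1-\beta}=1+\frac\gamma2$. For a small parameter $\eta>0$ define
\begin{equation}\label{E:param}
b:=1+\sqrt\eta,\qquad a:=\frac{b\gamma}2+\eta=b\mu\beta+\eta,\qquad\gamma_\eta:=\gamma+7\sqrt\eta .
\end{equation}
Since $\gamma<1$, we can fix $\eta_0>0$ with $\gamma_{\eta_0}<1$. We always take $\eta\le\eta_0$, so that $b<\frac87$, $b\mu<2$ and $2a<1$.

We also fix a sequence $K=(K_N)_{N\ge0}$ with $K_N\ge K_N^0$, where $K^0_N$ are the dimensional constants of Lemma \ref{L:local} below. For $0<\tau<1$, a field $w$ on $\T$ is called \emph{$(\tau,\eta)$-regular} if
\[
[w]_{N+1}\le K_N\,\tau^{\eta-1-\mu N}\qquad\text{for all }N\ge0 .
\]

\begin{definition}\label{D:chain}
A \emph{chain} is a field $v$ on $\T\times[0,T]$, right-continuous in time, with finitely many break points in $(0,T)$. On each of the intervals into which these points divide $[0,T]$, it solves the Euler equations and is smooth up to the endpoints.

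A break point $t_0$ is a \emph{jump of size $\tau$ at level $\eta$} if
\begin{itemize}
\item[(i)] the \emph{window} $[t_0,t_0+\tau]$ lies in $(0,T)$ and contains no other break point;
\item[(ii)] $v(t_0-)$ and the fields $v(t)$, $t\in[t_0,t_0+\tau]$, are $(\tau,\eta)$-regular;
\item[(iii)] $\|\cR(v(t_0-)-v(t_0))\|_0\le\tau^{1+2a}$.
\end{itemize}
\end{definition}

\begin{remark}\label{R:mono}
Windows of different jumps are disjoint. A $(\tau,\eta)$-regular field is $(\tau',\eta')$-regular for all $\tau'\le\tau$ and $\eta'\le\eta$. Since $a$ increases with $\eta$, a jump of size $\tau$ at level $\eta$ is also a jump of size $\tau$ at every level $\eta'\le\eta$.
\end{remark}

\begin{proposition}\label{P:step}
There is $\tau_*=\tau_*(d,\beta,\eta,K)>0$ with the following property. Let $v$ be a chain with a jump $t_0$ of size $\tau\le\tau_*$ at level $\eta$. Then there is a chain $\tilde v$, equal to $v$ outside $[t_0,t_0+\tau)$, whose break points in $[t_0,t_0+\tau]$ are jumps at level $\eta$ with windows contained in $[t_0,t_0+\tau]$. There are at most $\tau^{1-b}$ of them, and their sizes $\tau_i$ satisfy
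\begin{equation}\label{E:content}
\tau_i\le\tau^b,\qquad\sum_i\tau_i^{\gamma_\eta}\le\tfrac12\tau^{\gamma_\eta}.
\end{equation}
Moreover, for all $t$ and all $0\le\sigma<1$,
\begin{equation}\label{E:incr}
\|\tilde v(t)-v(t)\|_\sigma\le\tau^{b\mu(\beta-\sigma)+\eta/2}.
\end{equation}
\end{proposition}

\section{Preliminary analytic facts}\label{S:prelim}

By a \emph{multiplier of order zero} we mean a Fourier multiplier $\mathcal T$ with a smooth $0$-homogeneous symbol which annihilates constants. It is bounded for the seminorm $[\,\cdot\,]_{1/2}$. Splitting into dyadic frequencies below and above $\lambda\ge2$ gives
\begin{equation}\label{E:CZ}
\|\mathcal Tf\|_0\le C\log\lambda\,\big(\|f\|_0+\lambda^{-1/2}[f]_{1/2}\big).
\end{equation}

\begin{lemma}\label{L:local}
There are dimensional constants $c_0>0$ and $K_N^0$, $N\ge0$, with the following property. Let $w_0$ be divergence free, with Fourier support in a ball of radius $\lambda\ge2$ about the origin, and let $[w_0]_1\le H$. Then the smooth solution $w$ with datum $w_0$ exists for $0\le t\le c_0/(H\log\lambda)$, and on this interval $[w(t)]_{N+1}\le K_N^0H\lambda^N$ for all $N\geq0$.
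\end{lemma}

\begin{proof}
Let $|||f|||_N=\sum_{j\le N}\lambda^{-j}[f]_j+\lambda^{-N-1/2}[f]_{N+1/2}$. This is the $C^{N+1/2}$ norm in the variable $\lambda x$. The gradient $G=\nabla w$ solves
\[
\partial_tG+w\cdot\nabla G=-G^2+\nabla^2\Delta^{-1}\tr G^2 .
\]
The standard transport and product estimates in H\"older spaces, together with \eqref{E:CZ}, give
\[
|||G(t)|||_N\le|||G(0)|||_N+C_N\log\lambda\int_0^t|||G|||_0\,|||G|||_N\,ds .
\]
By Bernstein's inequality, $|||G(0)|||_N\le C_NH$. The case $N=0$ gives existence and $|||G|||_0\le CH$ on the stated interval. Gronwall's lemma gives the other cases.
\end{proof}

From here to the end of Section \ref{S:proofstep} we fix $\eta$ and a jump $t_0$ of size $\tau$ of a chain $v$. Time is restricted to its window, and $\tau$ is taken as small as needed. Set
\[
\kappa:=\tau^\eta,\qquad\lambda:=\tau^{-\mu},\qquad\Lambda:=\lceil\tau^{-b\mu+\eta}\rceil,\qquad D:=\partial_t+v\cdot\nabla .
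\]
The integer $\Lambda$ will be the frequency of the waves. By \eqref{E:param},
\begin{equation}\label{E:small}
\tau^{1+a}\lambda\le\kappa,\qquad\lambda/\Lambda\le\kappa .
\end{equation}

A \emph{profile} is a function $f(x,t,\theta)$ which is $2\pi$-periodic in $\theta$. We write $\langle f\rangle$ for its mean in $\theta$. If $\langle f\rangle=0$, then $\partial_\theta^{-1}f$ is its primitive with mean zero. The operators $\nabla$ and $\dv$ act on profiles at fixed $\theta$.

We write $f=\cO(A)$ if for all integers $N,n\ge0$ and all $\eps>0$
\[
|\nabla^N\partial_\theta^nf|\le C\tau^{-\eps}A\lambda^N .
\]
Here, and in the notation $\lesssim$, constants may depend on $d,\beta,\eta,K,\eps$ and the orders of differentiation, but not on $\tau$, $A$ or the chain. We shall perform a finite number of operations, which does not depend on $\tau$. By Definition \ref{D:chain}, $\nabla v=\cO(\kappa/\tau)$.

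For a function $f$ given at a time $t_1$, we denote by $f^\sharp$ the solution of $Df^\sharp=0$ with $f^\sharp(t_1)=f$. Vectors and matrices are transported component by component.

\begin{lemma}\label{L:rules}
\emph{(i)} We have $\cO(A)\,\cO(A')=\cO(AA')$ and $\nabla\cO(A)=\cO(\lambda A)$. The operators $\partial_\theta$, $\partial_\theta^{-1}$, $\langle\cdot\rangle$ and the multipliers of order zero preserve $\cO(A)$. If $f=\cO(1)$ has values in a fixed compact subset of the domain of a smooth function $\Phi$, then $\Phi(f)=\cO(1)$.

\emph{(ii)} If $\nabla w=\cO(\kappa/\tau)$, $(\partial_t+w\cdot\nabla)f=\cO(A/\tau)$ and $f(t_1)=\cO(A)$, then $f=\cO(A)$. Moreover, $\nabla(k\cdot x)^\sharp=k+\cO(\kappa)$ for every fixed $k\in\Z^d$.
\end{lemma}

\begin{proof}
Part (i) follows from the product and chain rules and from \eqref{E:CZ}. For (ii), differentiate the equation $N$ times. The commutator is bounded by $C\sum_{j=1}^N[w]_j[f]_{N+1-j}$, and $\tau[w]_j\lesssim\lambda^{j-1}$. We conclude by Gronwall's lemma and induction on $N$. The same argument applies to $g=\nabla(k\cdot x)^\sharp-k$, which solves $Dg_i=-\partial_iv_j\,(k_j+g_j)$ with $g(t_1)=0$.
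\end{proof}

\begin{lemma}\label{L:osc}
Fix $k\in\Z^d\setminus\{0\}$. Let $\varphi-k\cdot x$ be periodic, with $\nabla\varphi=k+\cO(\kappa^{1/2})$. Let $V=\cO(A)$ be a vector profile with $\langle V\rangle=0$, and let $W(x)=V(x,\Lambda\varphi(x))$. Then, for all $N$ and $M$,
\[
[W]_N\lesssim\tau^{-\eps}A\Lambda^N,\qquad\|\cR\cP W\|_0\lesssim\tau^{-\eps}A/\Lambda,\qquad\Big|\int_{\T}W\Big|\lesssim\tau^MA .
\]
\end{lemma}

\begin{proof}
The first bound is the chain rule. The profile $H=\Lambda^{-1}|\nabla\varphi|^{-2}\partial_\theta^{-1}V\otimes\nabla\varphi$ is $\cO(A/\Lambda)$, and
\[
W=\dv\big[H(x,\Lambda\varphi)\big]-(\dv H)(x,\Lambda\varphi).
\]
The profile $\dv H$ has mean zero in $\theta$ and is $\cO(\kappa A)$ by \eqref{E:small}. Repeating the argument $j$ times, we get $W=\dv[H'(x,\Lambda\varphi)]+V'(x,\Lambda\varphi)$ with $H'=\cO(A/\Lambda)$ and $V'=\cO(\kappa^jA)$. Take $j$ large and apply \eqref{E:CZ}, with $\Lambda$ in place of $\lambda$, to the multiplier $\cR\cP\dv$.
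\end{proof}

The last lemma puts the linearized Euler operator in divergence form.

\begin{lemma}\label{L:lin}
Let $S(x,t)$ be any smooth matrix field and $z=\cP\dv S$. Then
\[
Dz+z\cdot\nabla v=\dv\big(DS+L(S)\big)+\text{a gradient},
\]
where $L$ is linear and $L(S)=\cO(\kappa A/\tau)$ whenever $S=\cO(A)$.
\end{lemma}

\begin{proof}
Put $g=\Delta^{-1}\dv\dv S$ and $\Omega_{lj}=\Delta^{-1}(\partial_jz_l-\partial_lz_j)$. Both are obtained from $S$ by multipliers of order zero. We have $z=\dv S-\nabla g$ and $z_l=\partial_j\Omega_{lj}$. Since $\dv v=0$ and $\Omega$ is antisymmetric,
\begin{align*}
Dz_i&=\partial_j(DS_{ij})-\partial_l(S_{ij}\partial_jv_l)+\partial_l(g\,\partial_iv_l)-\partial_i(Dg),\\
z\cdot\nabla v_i&=\partial_j(\Omega_{lj}\partial_lv_i).
\end{align*}
So we can take $L(S)_{ij}=-S_{il}\partial_lv_j+g\,\partial_iv_j+\Omega_{lj}\partial_lv_i$.
\end{proof}

\section{Construction of the approximate solution}\label{S:constr}

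\subsection{A single wave}
We describe the mean flow as $v+\cP\dv S$. The next lemma says that one wave removes, to leading order, one rank-one component of $S$.

\begin{lemma}\label{L:wave}
Fix $M\in\N$, $c_1>0$ and two orthogonal vectors $e,k\in\Z^d\setminus\{0\}$. Let $J=[t_1,t_2]$ lie in the window, and let $\chi:J\to[0,1]$ be a step function with $m:=\int_J\chi^2\ge c_1\tau$. Let $0<\delta\le\tau^{2a}$. Suppose that a matrix field $S_1$ and a function $s$ on $\T$ are both $\cO(\delta\tau)$.

Then, for $\tau$ small, there are a matrix field $S$, a phase $\varphi$ and a vector profile $V$ on $J$, continuous in time and smooth wherever $\chi$ is constant, such that:
\begin{itemize}
\item[(a)] $S(t_1)=S_1$, $S=\cO(\delta\tau)$, and
\[
S(t_2)=(S_1-s\,e\otimes e)^\sharp(t_2)+\cO(\kappa^{1/2}\delta\tau);
\]
\item[(b)] $\varphi-k\cdot x$ is periodic, $\nabla\varphi=k+\cO(\kappa^{1/2})$, $V=\cO(\delta^{1/2})$ and $\langle V\rangle=0$;
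\item[(c)] on each interval where $\chi$ is constant, the field
\begin{equation}\label{E:u}
u:=v+\cP\dv S+\chi V(x,t,\Lambda\varphi)
\end{equation}
satisfies
\begin{equation}\label{E:res}
\|\cP(\partial_tu+u\cdot\nabla u)\|_{L^2}+\|u-\cP u\|_{C^1}\le\tau^M .
\end{equation}
\end{itemize}
The constants do not depend on $\chi$ or $\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1. The initial profile.}
Let $c:=\delta+2\|s\|_0/m$ and $\alpha:=(c+s/m)^{1/2}$. Then $c=\cO(\delta)$ and $\frac12\le\alpha^2/c\le\frac32$, so that $\alpha=\cO(\delta^{1/2})$. Define
\[
V_1:=\sqrt2\,\alpha\cos\theta\;e+\frac{\sqrt2\sin\theta}{\Lambda|k|^2}\big((k\cdot\nabla\alpha)\,e-(e\cdot\nabla\alpha)\,k\big).
\]
The second term has zero divergence and is $\cO(\kappa\delta^{1/2})$. Therefore
\begin{equation}\label{E:V1}
k\cdot V_1+\Lambda^{-1}\partial_\theta^{-1}\dv V_1=0,\qquad\langle V_1\otimes V_1\rangle=\Big(c+\frac sm\Big)e\otimes e+\cO(\kappa\delta).
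\end{equation}

\emph{Step 2. The two-scale system.}
The unknowns are $Y=(S,\psi,V,q)$. Here $\psi$ is a periodic function, and $V$, $q$ are profiles with mean zero in $\theta$. We use the abbreviations
\begin{gather*}
z=\cP\dv S,\qquad\bar u=v+z,\qquad\varphi=(k\cdot x)^\sharp+\psi,\qquad\xi=\nabla\varphi,\\
Z=-\partial_\theta^{-1}\dv V,\qquad F=-V\cdot\nabla\bar u-\chi\big(V\cdot\nabla V+Z\,\partial_\theta V-\dv\langle V\otimes V\rangle\big),\\
G=F-\xi\,\partial_\theta q-\Lambda^{-1}\nabla q .
\end{gather*}
An integration by parts in $\theta$ gives $\langle Z\,\partial_\theta V\rangle=\langle V\dv V\rangle$. Hence $\langle F\rangle=\langle G\rangle=0$. The system is
\begin{align}
DS&=-L(S)-z\otimes z-\chi^2\big(\langle V\otimes V\rangle-c\,e\otimes e\big),\label{E:S}\\
D\psi&=-z\cdot\xi,\label{E:psi}\\
DV&=-z\cdot\nabla V+G,\label{E:V}\\
q&=|\xi|^{-2}\partial_\theta^{-1}Q,\label{E:q}
\end{align}
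where
\[
Q:=\xi\cdot\big(F-V\cdot\nabla\bar u-\Lambda^{-1}\nabla q\big)+\Lambda^{-1}\partial_\theta^{-1}\big(\dv G-\partial_i\bar u_j\,\partial_jV_i\big).
\]
The data are $(S,\psi,V)=(S_1,0,V_1)$ at time $t_1$. After integrating \eqref{E:S}--\eqref{E:V} along the flow of $v$, the system reads
\[
Y=Y^0+\mathcal N(Y),\qquad Y^0=(S_1^\sharp,0,V_1^\sharp,0).
\]

\emph{Step 3. Approximate solution of the system.}
We write $Y=\cO_*(A)$ if
\[
S=\cO(A\kappa^{-1/2}\delta\tau),\quad\psi=\cO(A\kappa^{1/2}/\lambda),\quad V=\cO(A\delta^{1/2}),\quad q=\cO(A\kappa^{1/2}\delta^{1/2}/\tau).
\]
Clearly $Y^0=\cO_*(1)$. Suppose that $Y=\cO_*(1)$. By \eqref{E:small} we have $\delta^{1/2}\lambda\le\kappa/\tau$, and Lemma \ref{L:rules} gives
\begin{gather*}
z=\cO(\kappa^{1/2}\delta^{1/2}),\qquad\nabla\bar u=\cO(\kappa/\tau),\qquad\xi=k+\cO(\kappa^{1/2}),\\
L(S)+z\otimes z=\cO(\kappa^{1/2}\delta),\qquad F=\cO(\kappa\delta^{1/2}/\tau),\qquad G=\cO(\kappa^{1/2}\delta^{1/2}/\tau).
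\end{gather*}
The right-hand sides of \eqref{E:S}, \eqref{E:psi}, \eqref{E:V} and \eqref{E:q} are therefore, in this order,
\[
\cO(\delta),\qquad\cO\Big(\frac{\kappa^{3/2}}{\lambda\tau}\Big),\qquad\cO\Big(\frac{\kappa^{1/2}\delta^{1/2}}\tau\Big),\qquad\cO\Big(\frac{\kappa\delta^{1/2}}\tau\Big).
\]
Integration in time gains a factor $\tau$ in the first three. Thus $\mathcal N(Y)=\cO_*(\kappa^{1/2})$.

Apart from the smooth factor $|\xi|^{-2}$, every term is multilinear in the unknowns, and we have estimated it by multiplying the bounds of its factors. The same computation therefore shows that, for $Y,Y'=\cO_*(1)$,
\[
Y-Y'=\cO_*(A)\quad\Longrightarrow\quad\mathcal N(Y)-\mathcal N(Y')=\cO_*(\kappa^{1/2}A).
\]
Put $Y^{j+1}=Y^0+\mathcal N(Y^j)$. By induction,
\[
Y^{j}-Y^0=\cO_*(\kappa^{1/2}),\qquad Y^{j+1}-Y^j=\cO_*(\kappa^{(j+1)/2}).
\]
Each iteration loses derivatives. This is harmless, because $\cO$ controls all spatial derivatives and we iterate a fixed number of times.

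We take $Y=Y^{j+1}$, with $j$ large depending on $M$ and $\eta$. It has the exact initial data, and it satisfies \eqref{E:S}--\eqref{E:q} up to errors $\cO(\kappa^{j/2}\tau^{-2})$. We call a term \emph{negligible} if it is $\cO(\kappa^{j/2}\tau^{-C})$ with $C$ independent of $j$.

Property (b) is now clear, and so is $S=\cO(\delta\tau)$. By \eqref{E:V1} and $Y^j-Y^0=\cO_*(\kappa^{1/2})$,
\[
DS=-\frac{\chi^2}m\,s^\sharp\,e\otimes e+\cO(\kappa^{1/2}\delta).
\]
Since $\int_J\chi^2=m$, this proves (a).

\emph{Step 4. The divergence.}
Let $\bar D=\partial_t+\bar u\cdot\nabla$ and $\Gamma=\xi\cdot V-\Lambda^{-1}Z$. Then $\dv u=\chi\Lambda(\partial_\theta\Gamma)(x,t,\Lambda\varphi)$. Up to negligible terms, $\bar D\varphi=0$ and $\bar DV=G$. Consequently, up to negligible terms,
\[
\bar D\xi_i=-\partial_i\bar u_j\,\xi_j,\qquad\bar D\dv V=\dv G-\partial_i\bar u_j\,\partial_jV_i .
\]
It follows that $\bar D\Gamma=Q-|\xi|^2\partial_\theta q$ up to negligible terms, and this expression is negligible by \eqref{E:q}. Since $\Gamma(t_1)=0$ by \eqref{E:V1}, Lemma \ref{L:rules}(ii) shows that $\Gamma$ is negligible. Now $u-\cP u$ is the sum of $\nabla\Delta^{-1}\dv u$ and the mean of $u$. The mean is controlled by Lemma \ref{L:osc}. For $j$ large we obtain $\|u-\cP u\|_{C^1}\le\frac12\tau^M$.

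\emph{Step 5. The momentum equation.}
Where $\chi$ is constant, and with all profiles evaluated at $\theta=\Lambda\varphi$,
\begin{align*}
\partial_tu+u\cdot\nabla u&=\bar D\bar u+\chi\big(\bar DV+\Lambda(\bar D\varphi)\partial_\theta V+V\cdot\nabla\bar u\big)+\chi^2\big(V\cdot\nabla V+(Z+\Lambda\Gamma)\partial_\theta V\big)\\
&=\bar D\bar u+\chi^2\dv\langle V\otimes V\rangle+\chi(G-F)+\text{negligible terms}.
\end{align*}
The term $G-F$, evaluated at $\theta=\Lambda\varphi$, is the gradient of $-\Lambda^{-1}q(x,t,\Lambda\varphi)$. Next,
\[
\bar D\bar u=Dv+(Dz+z\cdot\nabla v)+\dv(z\otimes z),
\]
and $Dv$ is a gradient because $v$ solves the Euler equations in the window. By Lemma \ref{L:lin} and \eqref{E:S}, the sum $\bar D\bar u+\chi^2\dv\langle V\otimes V\rangle$ is a gradient up to a negligible term. For $j$ large this proves (c).
\end{proof}

\subsection{The cut-off functions}\label{Ss:cut}
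Fix $M:=2d+22$ and an integer $R$ with $R\eta/2\ge M+2$. Let $e_1,\dots,e_d$ be the standard basis and let
\[
\mathcal E:=\{e_i\}_{i}\cup\{e_i+e_j\}_{i<j}.
\]
The matrices $e\otimes e$, $e\in\mathcal E$, form a basis of the symmetric matrices. Since $d\ge2$, we can choose for each $e\in\mathcal E$ an orthogonal vector $k\in\Z^d\setminus\{0\}$.

Divide $[t_0,t_0+\frac\tau2]$ into $R$ equal \emph{rounds}. Divide each round into equal \emph{slots}, one for each $e\in\mathcal E$. Divide each slot into equal \emph{cells} of length between $2\tau^b$ and $3\tau^b$. Set
\begin{equation}\label{E:n}
n:=\big\lceil\tau^{-b(b-1)\gamma-5\eta}\big\rceil .
\end{equation}
We have
\[
b(b-1)\gamma+5\eta=(b-1)(b\gamma+5\sqrt\eta)<(b-1)\gamma_\eta<b-1 .
\]
Thus $n\tau^b/\tau\to0$ as $\tau\to0$. This is where the assumption $\beta<\frac13$ is needed.

On each slot we let $\chi$ be constant on the cells, with the successive values
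\[
0,\tfrac1n,\tfrac2n,\dots,1,1,\dots,1,\dots,\tfrac2n,\tfrac1n,0 .
\]
For small $\tau$, the function $\chi$ equals $1$ on at least half of each slot. Hence it satisfies the hypothesis of Lemma \ref{L:wave} with $c_1$ independent of $\tau$.

\subsection{Definition of $u$}
We start from $S(t_0):=\cR(v(t_0-)-v(t_0))$. By Definition \ref{D:chain} and \eqref{E:CZ}, we have $\|S(t_0)\|_0\le\tau^{1+2a}$, and $[S(t_0)]_{N'}\lesssim\lambda^{N'}$ for every $N'\ge2$. Interpolating between these bounds, with $N'$ much larger than a given order $N$, we get
\[
S(t_0)=\cO(\delta_0\tau),\qquad\delta_0:=\tau^{2a}.
\]

Put $\delta_l=\kappa^{l/2}\delta_0$, and suppose that $S=\cO(\delta_l\tau)$ at the beginning of round $l\in\{0,\dots,R-1\}$. Replace $S$ by $\cR\cP\dv S$. This changes neither $\cP\dv S$ nor the bound, and it makes $S$ symmetric. We can then write
\[
S=\sum_{e\in\mathcal E}s_e\,e\otimes e,\qquad s_e=\cO(\delta_l\tau).
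\]
We apply Lemma \ref{L:wave} on the slots of the round, one after the other, with $\delta=\delta_l$. On the slot of $e$, we take for $S_1$ the value of $S$ reached so far, and for $s$ the function $s_e^\sharp$ at the beginning of that slot. By (a), at the end of the round $S=\cO(\kappa^{1/2}\delta_l\tau)=\cO(\delta_{l+1}\tau)$.

Formula \eqref{E:u} now defines a field $u$ on $[t_0,t_0+\frac\tau2]$. It is smooth on each cell and satisfies \eqref{E:res} there. Since $\chi=0$ on the first and last cell of each slot, $u$ is continuous in time except where $\chi$ changes its value. There it jumps by $\pm\frac1nV(x,t,\Lambda\varphi)$. By the choice of $S(t_0)$ and of $R$,
\begin{equation}\label{E:ends}
u(t_0)=v(t_0-),\qquad\|(u-v)(t_0+\tfrac\tau2)\|_0\le\tau^M .
\end{equation}
Finally, $\cP\dv S=\cO(\tau^a)$ and $\tau^{\eta-1}\le\tau^a\Lambda\le2\tau^{-b+2\eta}$. Hence Lemma \ref{L:osc} gives
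\begin{equation}\label{E:ubounds}
[u-v]_N\lesssim\tau^{a-\eps}\Lambda^N,\qquad[u]_{N+1}\lesssim\tau^{-b+2\eta-\eps}\Lambda^N\qquad(N\ge0).
\end{equation}
By \eqref{E:CZ}, the second bound also holds for $\cP u$.

\section{Proof of the main perturbation step}\label{S:proofstep}

\subsection{Exact solutions on the cells}
Let $\lambda':=\tau^{-b\mu}$. Let $\Pi$ be a smooth Fourier truncation whose symbol equals $1$ for frequencies up to $\lambda'/2$ and vanishes beyond $\lambda'$. On each cell $[t_i,t_{i+1}]$, let $w_i$ be the solution of the Euler equations with
\[
w_i(t_i)=\Pi\cP u(t_i+).
\]
Since $b<2$, the bounds \eqref{E:ubounds} give $[w_i(t_i)]_1\le\tau^{-b+b\eta}$. Also $\tau^b\cdot\tau^{-b+b\eta}\log\lambda'\to0$ as $\tau\to0$. By Lemma \ref{L:local}, $w_i$ exists on the whole cell and is $(\tau^b,\eta)$-regular there.

We claim that on the cell
\begin{equation}\label{E:close}
\|u-w_i\|_{C^1}\le\tau^6 .
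\end{equation}
Since $\Lambda/\lambda'\le2\tau^\eta$, the bounds \eqref{E:ubounds} give $\|\cP u(t_i+)-w_i(t_i)\|_0\lesssim\tau^{\eta N-2}$ for every $N$. This is at most $\tau^M$ if $N$ is large. By \eqref{E:res} and $\|u\|_{C^1}\lesssim\tau^{-2}$, the divergence-free field $U=\cP u$ satisfies
\[
\|\partial_tU+\cP(U\cdot\nabla U)\|_{L^2}\lesssim\tau^{M-2}.
\]
The energy estimate for the difference reads
\[
\frac d{dt}\|U-w_i\|_{L^2}\lesssim[w_i]_1\|U-w_i\|_{L^2}+\tau^{M-2}.
\]
As $\tau^b[w_i]_1\lesssim1$, we get $\|u-w_i\|_{L^2}\lesssim\tau^{M-2}$. Both $u$ and $w_i$ have $H^{d+3}$ norm $\lesssim\tau^{-2(d+3)}$. Therefore
\[
\|u-w_i\|_{C^1}\lesssim\|u-w_i\|_{L^2}^{1/2}\|u-w_i\|_{H^{d+3}}^{1/2}\lesssim\tau^{M/2-d-4}=\tau^7,
\]
which proves \eqref{E:close}.

Define $\tilde v=w_i$ on each $[t_i,t_{i+1})$, and $\tilde v=v$ outside $[t_0,t_0+\frac\tau2)$. This is a chain. Its break points in the window are the endpoints of the cells, and there are at most $\tau^{1-b}$ of them. By \eqref{E:ubounds}, \eqref{E:close} and interpolation,
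\[
\|\tilde v-v\|_\sigma\lesssim\tau^{a-\eps}\Lambda^\sigma\le\tau^{b\mu(\beta-\sigma)+\eta-\eps},
\]
uniformly in $\sigma\in[0,1)$. This proves \eqref{E:incr}.

\subsection{The new jumps}
We assign the size $\tau^b$ to the break points at which $\chi$ changes its value, and the size $\tau^2$ to all the others, including $t_0$ and $t_0+\frac\tau2$. These sizes are smaller than the length of a cell. Hence the new windows lie in the old one and satisfy (i) of Definition \ref{D:chain}. Condition (ii) follows from the regularity of $w_i$ and $v$ and from Remark \ref{R:mono}. It remains to check (iii).

At a break point of size $\tau^2$, the estimates \eqref{E:ends} and \eqref{E:close} give
\[
\|\cR(\tilde v(t_i-)-\tilde v(t_i))\|_0\lesssim\tau^6 .
\]
This is less than $(\tau^2)^{1+2a}$, because $2a<1$.

At a break point of size $\tau^b$, the difference $\tilde v(t_i-)-\tilde v(t_i)$ equals $\pm\frac1nV(x,t_i,\Lambda\varphi)$ up to an error at most $2\tau^6$. It is divergence free with mean zero, so we may apply $\cR\cP$ in place of $\cR$. Lemma \ref{L:osc} and \eqref{E:n} give
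\[
\|\cR(\tilde v(t_i-)-\tilde v(t_i))\|_0\lesssim\frac{\tau^{a-\eps}}{n\Lambda}+\tau^6\lesssim\tau^{b+b^2\gamma+5\eta-\eps}.
\]
This is less than $(\tau^b)^{1+2a}=\tau^{b+b^2\gamma+2b\eta}$.

\subsection{Counting the jumps}
There are $2nR\,|\mathcal E|$ jumps of size $\tau^b$ and at most $\tau^{1-b}$ jumps of size $\tau^2$. Since $\gamma_\eta-b\gamma-5\sqrt\eta=(2-\gamma)\sqrt\eta$, we obtain
\[
\sum_i\tau_i^{\gamma_\eta}\lesssim n\,\tau^{b\gamma_\eta}+\tau^{1-b+2\gamma_\eta}\lesssim\tau^{\gamma_\eta}\big(\tau^{(2-\gamma)\eta}+\tau^{\gamma_\eta-\sqrt\eta}\big).
\]
Both exponents in the bracket are positive, so \eqref{E:content} holds for small $\tau$. This completes the proof of Proposition \ref{P:step}.\qed

\section{Proof of Theorem \ref{T:main}}\label{S:main}

\subsection{Removal of all jumps}

\begin{proposition}\label{P:iter}
There is $\vartheta_0=\vartheta_0(d,\beta,K)>0$ with the following property. Let $v^0$ be a chain all of whose break points are jumps of size $\tau_0\le\vartheta_0$ at level $\eta_0$. Then there is $v\in\cS_\beta$ which equals $v^0$ outside the windows and satisfies
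\[
\sup_t\|v(t)-v^0(t)\|_\beta\le\frac C{|\log\tau_0|},
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
\emph{Step 1. The iteration.}
To reach the exact dimension we let $\eta$ tend to zero along the iteration. Put $\eta_j=2^{-j}\eta_0$. Choose $\frac12>\vartheta_0>\vartheta_1>\dots\to0$ such that $\vartheta_j\le\tau_*(d,\beta,\eta_j,K)$ and
\[
\tau^{\eta_j/2}\le|\log\tau|^{-2},\qquad\tau^{\sqrt{\eta_j}}\le\tfrac12\qquad\text{for all }\tau\le\vartheta_j .
\]
Let $\eta(\tau)=\eta_j$ for $\tau\in(\vartheta_{j+1},\vartheta_j]$.

Suppose that every break point of a chain $v^l$ is a jump of some size $\tau\le\vartheta_0$ at level $\eta(\tau)$. Apply Proposition \ref{P:step} to each of them, with $\eta=\eta(\tau)$, and call the result $v^{l+1}$. The new jumps in a window are called the \emph{children} of the old one. By Remark \ref{R:mono}, the chain $v^{l+1}$ has the same property as $v^l$.

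Let $\mathcal J_l$ be the list of the sizes of the jumps of $v^l$. They are at most $2^{-l}\tau_0$. If $\gamma'>\gamma$, then for $l$ large every $\tau\in\mathcal J_l$ satisfies $\gamma_{\eta(\tau)}\le\gamma'$. In that case \eqref{E:content} holds with the exponent $\gamma'$ as well. Therefore
\begin{equation}\label{E:sum}
\sum_{\tau\in\mathcal J_l}\tau^{\gamma'}\le C_{\gamma'}2^{-l}\qquad\text{for all }l\text{ and all }\gamma'>\gamma .
\end{equation}

\emph{Step 2. Convergence to a solution.}
The windows of $v^l$ are disjoint, so \eqref{E:incr} gives
\[
\sup_t\|v^{l+1}(t)-v^l(t)\|_\beta\le\big(|\log\tau_0|+l\log2\big)^{-2}.
\]
Hence $v^l$ converges in $C^\beta(\T)$, uniformly in time, to a field $v$ which satisfies the stated estimate.

Let $f=v^l(t_i-)-v^l(t_i)$ be a jump of size $\tau$. Since $f=\dv\cR f$, interpolation gives
\[
\|f\|_0\le C\|\cR f\|_0^{1/2}[f]_1^{1/2}\le CK_0^{1/2}\tau^{\eta(\tau)}.
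\]
This tends to zero with $\tau$, so $v$ is continuous. If we test the equation for $v^l$ with a smooth divergence-free field $\phi$, the only error comes from the jumps. It is at most $C\sup|\nabla\phi|\sum_{\tau\in\mathcal J_l}\tau$, which tends to zero by \eqref{E:sum}. Thus $v$ solves the Euler equations.

For $\beta>0$, let $v_\ell$ be the spatial mollification of $v$ at scale $\ell$. Then $\|v-v_\ell\|_0\le C\ell^\beta$. Since $\cP$ is bounded on $C^\beta$, the equation gives $\|\partial_tv_\ell\|_0\le C\ell^{\beta-1}$. Choosing $\ell=|t-t'|$, we see that $v$ is $\beta$-H\"older in time too.

\emph{Step 3. The singular set.}
Let $\Sigma_l$ be the union of the windows of $v^l$, and let $\Sigma=\bigcap_l\Sigma_l$. This set is closed. Outside $\Sigma_l$ we have $v=v^l$, so $v$ is smooth outside $\Sigma$.

Let $0<\rho<\tau_0$. Every point of $\Sigma$ lies in a window of size at most $\rho$ whose parent has size larger than $\rho$. By \eqref{E:sum}, there are at most $C_{\gamma'}\rho^{-\gamma'}$ such parents in all generations together. A parent of size $\tau>\rho$ has at most $\tau^{-\sqrt{\eta(\tau)}}\le C_\eps\rho^{-\eps}$ children, for every $\eps>0$. So $\Sigma$ is covered by $C\rho^{-\gamma'-\eps}$ intervals of length $\rho$. Its upper Minkowski dimension is therefore at most $\gamma$.

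\emph{Step 4. Integrability in time.}
Let $1\le r<\infty$ and $0\le\sigma<\sigma_r$. By \eqref{E:incr},
\[
\int_0^T\|v^{l+1}-v^l\|_\sigma^r\,dt\le\sum_{\tau\in\mathcal J_l}\tau^{1+rb\mu(\beta-\sigma)},\qquad b=1+\sqrt{\eta(\tau)} .
\]
The condition $\sigma<\sigma_r$ is equivalent to $1+r\mu(\beta-\sigma)>\gamma$. Since $b\to1$ as $l\to\infty$, the right-hand side is at most $C2^{-l}$ by \eqref{E:sum}. Hence $v\in L^r(0,T;C^\sigma)$.
\end{proof}

\subsection{The first chain}
Let $u=(1-\zeta)v_1+\zeta v_2$, where $\zeta(t)$ is smooth, vanishes for $t\le0.4\,T$ and equals $1$ for $t\ge0.6\,T$. By the classical local theory, the solutions with data $u(t)$, $t\in[0,T]$, exist on a common time interval with uniform bounds on each spatial derivative. Choose $K$ so that $K_N$ bounds the seminorms $[\,\cdot\,]_{N+1}$ of all these solutions, and put $\tau_0=\vartheta_0$.

For small $\rho>0$, let $t_i$ be the multiples of $2\rho\tau_0$ in $[0.35\,T,\,0.65\,T]$. Let $w$ be the chain which starts as $v_1$ and is restarted from the datum $u(t_i)$ at each $t_i$. It equals $v_2$ after the last break point, and $\|w(t_i-)-w(t_i)\|_0\le C\rho\tau_0$.

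The rescaled field $v^0(x,t)=\rho\,w(x,\rho t)$ is a chain on $[0,T/\rho]$. Its break points are at distance $2\tau_0$ from each other, and its discontinuities have supremum norm at most $C\rho^2\tau_0$. If $\rho$ is small, they are jumps of size $\tau_0$ at level $\eta_0$. We apply Proposition \ref{P:iter} and undo the rescaling. This gives the solution $v$ of Theorem \ref{T:main}.

\subsection{Optimality}
Let $v\in\cS_\beta$ have non-constant energy. The following arguments are of the kind used in \cite{Ise1,DH,DI}, and we include them for completeness. Let $E_\ell$ be the energy of $v_\ell$. For $0<\sigma<1$, the commutator estimate of \cite{CET} gives
\begin{equation}\label{E:CET}
|E-E_\ell|\le C\ell^{2\sigma}\|v\|_\sigma^2,\qquad|E_\ell'|\le C\ell^{3\sigma-1}\|v\|_\sigma^3 .
\end{equation}

If $\beta>0$, taking $\sigma=\beta$ and $\ell=|t-t'|^\mu$ shows that $E\in C^\gamma$. Since $E$ is locally constant outside $\Sigma$, the set $E(\Sigma)$ contains an interval. Hence $\mathcal H^\gamma(\Sigma)>0$. If $\beta=0$ it suffices that $\Sigma\ne\emptyset$. In both cases the Hausdorff and Minkowski dimensions of $\Sigma$ equal $\gamma$.

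Suppose now that $v\in L^r_tC^\sigma_x$ with $\sigma>\sigma_r$. If $r<3$, interpolation with $L^\infty_tC^\beta_x$ gives the same situation with $r=3$. We may therefore assume that $r\ge3$ and $\sigma<1$. Let $\zeta_\rho(t)$ be a cut-off which equals $1$ near $\Sigma$, is supported in the $\rho$-neighbourhood of $\Sigma$, and satisfies $|\zeta_\rho'|\le C/\rho$. Its support has measure at most $C\rho^{1-\gamma'}$ for every $\gamma'>\gamma$. For $\phi\in C_c^\infty(0,T)$, the bounds \eqref{E:CET} and H\"older's inequality give
\begin{align*}
\Big|\int E\phi'\Big|=\Big|\int E\,(\phi\zeta_\rho)'\Big|&\le\int|E-E_\ell|\,|(\phi\zeta_\rho)'|+\int|E_\ell'|\,|\phi\zeta_\rho|\\
&\le C\ell^{2\sigma}\rho^{-1+(1-\gamma')(1-2/r)}+C\ell^{3\sigma-1}\rho^{(1-\gamma')(1-3/r)} .
\end{align*}
Take $\rho=\ell^{1-\beta}$. As $\gamma'\to\gamma$, the two exponents of $\ell$ tend to $2(\sigma-\sigma_r)$ and $3(\sigma-\sigma_r)$, which are positive. Letting $\ell\to0$ we find that $E$ is constant, a contradiction. Theorem \ref{T:main} is proved.\qed

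\section{Admissible initial data}\label{S:data}

\begin{proof}[Proof of Theorem \ref{T:cauchy}]
\emph{Step 1. The datum.}
We may assume that $\bar v_0$ has mean zero. We may also assume that $\bar v_0\ne0$, since otherwise we can replace it by a small steady shear flow. Its classical solution $w$ exists on $[0,T']$ for some $T'>T$. For $0<\rho<1$, the field $w_\rho(x,t)=\rho\,w(x,\rho t)$ is a smooth solution with smaller energy. Choose $K$ so that $K_N\ge\sup_t[w(t)]_{N+1}$.

Given a small $\tau_0$, consider the chain which equals $w$ for $t<\tau_0$ and $w_\rho$ for $t\ge\tau_0$. If $\rho$ is close enough to $1$, its break point is a jump of size $\tau_0$ at level $\eta_0$. Proposition \ref{P:iter} gives a solution $v'\in\cS_\beta$ on $[0,T']$.

The energy of $v'$ is continuous, and for $t\ge2\tau_0$ it is smaller than its initial value. Let $t_1\le2\tau_0$ be the last time at which it attains its maximum, and set
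\[
v_0:=v'(t_1),\qquad v(t):=v'(t_1+t)\quad(0\le t\le T).
\]
Then $v\in\cS_\beta$ and $E(t)<E(0)$ for all $t\in(0,T]$. By the estimate in Proposition \ref{P:iter}, $v_0\to\bar v_0$ in $C^\beta$ as $\tau_0\to0$ and $\rho\to1$.

\emph{Step 2. Infinitely many solutions.}
The singular set of $v$ is closed and has measure zero. Hence $v$ is smooth on some closed interval $I\subset(0,t_*)$ of positive length. Its energy on $I$ is a constant smaller than $E(0)$.

Let $t'<t''$ be interior points of $I$. Let $v_\epsilon$ be the smooth solution with
\[
v_\epsilon(t')=v(t')+\epsilon\sin(x_2)\,e_1 .
\]
For small $\epsilon>0$ it exists on $I$, and it converges smoothly to $v$ as $\epsilon\to0$. Choose a new sequence $K$ adapted to this family.

On $I$, consider the chain which equals $v_\epsilon$ on $[t',t'')$ and $v$ elsewhere. For every small $\tau_0$, and for $\epsilon$ small depending on $\tau_0$, its two break points are jumps of size $\tau_0$ at level $\eta_0$. Proposition \ref{P:iter} turns it into a solution on $I$ which equals $v$ near the endpoints of $I$ and equals $v_\epsilon\neq v$ on $(t'+\tau_0,t'')$. We extend it by $v$ outside $I$.

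We obtain solutions in $\cS_\beta$ with datum $v_0$. They differ from $v$ on $I$, and they converge uniformly to $v$ as $\tau_0,\epsilon\to0$. Hence infinitely many of them are pairwise distinct on $[0,t_*]$. For $\tau_0$ and $\epsilon$ small, their energy is less than $E(0)$ at all positive times.
\end{proof}

\end{document}
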